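\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}

\title{Asymmetric Wonderful Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective rational varieties, in every complex dimension $n\geq 16$, whose only homeomorphism of finite order is the identity. This answers the question of Raymond and Schultz on simply connected asymmetric manifolds. The proof uses wonderful models whose cohomology is not generated by divisors, admissible monomials, and the Borel construction.
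\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected topological manifold. It is called \emph{asymmetric} if its group of homeomorphisms is torsion free, or equivalently if every continuous action of a compact Lie group on $M$ is trivial. On a smooth asymmetric manifold, no Riemannian metric has a nontrivial isometry. In 1976 Raymond and Schultz asked whether an asymmetric manifold can be simply connected (see \cite{BH,Puppe07}). In this article we show that it can, and that it can even be a rational projective variety.

The first asymmetric manifolds were aspherical \cite{CRW}. There, as in later examples \cite{Bloomberg}, the obstruction comes from the fundamental group. Puppe interpreted the cohomology of a fixed set as a deformation of the cohomology algebra \cite{Puppe78}, and used rigid algebras to obtain simply connected $6$-manifolds without orientation preserving symmetries \cite{Puppe95}. This method does not exclude involutions that act by $(-1)^k$ on $H^{2k}$, as complex conjugation does on algebraic classes. An attempt to exclude them in the smooth category had to be corrected \cite{Kreck}, and Olbermann showed that some of Puppe's manifolds have many involutions \cite{Olbermann}. We refer to \cite{AD,Puppe07,Mundet} for surveys. We know of no earlier simply connected asymmetric manifold, in any dimension.

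Our main result (Theorem \ref{thm:main}) gives, for every $n\geq 16$, infinitely many homotopy types of smooth projective rational $n$-folds $X$ with the following property: every closed topological manifold with the integral cohomology ring of $X$ is asymmetric. No smoothness or local linearity is assumed of the actions.

The construction comes from the work of Giordani, Pagaria and Siconolfi \cite{GPS} on wonderful models whose building set is not well-connected. They allow centres whose cohomology does not come from the ambient variety, and keep the classes of such centres as additional generators. They control the resulting ring by deletion-contraction and a basis of admissible monomials. We need both ingredients. The admissible monomials of a toric wonderful model attached to a graph let us prove a rigidity statement, in the spirit of Puppe, for all primes at once. The additional generators, carried by an abelian surface with complex multiplication, exclude conjugation; no ring generated by divisors can do this. The device of recording an endomorphism in a cohomology ring by four subspaces is due to Voisin \cite{Voisin}. Charles \cite{Charles} and Schreieder \cite{Schreieder} used it to distinguish conjugate varieties.

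Section \ref{sec:blowups} states the blowup formula, and Section \ref{sec:graph} describes the toric wonderful model of a graph. In Section \ref{sec:construction} we define $X$ and state the main theorem. The automorphisms of its cohomology ring are studied in Section \ref{sec:aut}. After a review of equivariant cohomology (Section \ref{sec:equivariant}), the central step is carried out in Section \ref{sec:lifting}, where certain relations are lifted to the Borel construction. The proof is completed in Section \ref{sec:proof}, and Section \ref{sec:real} discusses real structures.

\section{Blowups along arbitrary centres}\label{sec:blowups}

Cohomology has integer coefficients unless stated otherwise. Let $\iota\colon Z\hookrightarrow Y$ be an embedding of smooth connected projective varieties, of codimension $r\geq2$. Let $X$ be the blowup of $Y$ along $Z$, let $\kappa\colon D\hookrightarrow X$ be the exceptional divisor, and let $\rho\colon D\to Z$ be the projection. Put $f=[D]$, and for $z\in H^*(Z)$ and $k\geq1$ write
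\[f^kz:=f^{k-1}\cdot\kappa_*\rho^*z .\]
We do not assume that $\iota^*$ is surjective, so $z$ alone need not be a class on $X$.

\begin{theorem}[{\cite[Theorem 3.2]{GPS}; see also \cite[\S 6.7]{Fulton}}]\label{thm:blowup}
The pullback $H^*(Y)\to H^*(X)$ and the maps $z\mapsto f^kz$, for $1\leq k<r$, are injective, and
\[H^*(X)=H^*(Y)\oplus fH^*(Z)\oplus\dots\oplus f^{r-1}H^*(Z).\]
For $y\in H^*(Y)$ one has $y\cdot f^kz=f^k(\iota^*y\cdot z)$ and $f^kz\cdot f^lz'=f^{k+l}(zz')$.
\end{theorem}

Integrating along the fibres of $\rho$ gives
\begin{equation}\label{eq:fibre}
\int_Xf^kz=0\quad(1\leq k<r),\qquad \int_Xf^rz=(-1)^{r-1}\int_Zz .
\end{equation}

\section{The toric wonderful model of a graph}\label{sec:graph}

Let $\Gamma$ be a finite simple graph with vertex set $V$, let $n=|V|$, and let $(u_i)_{i\in V}$ be the coordinates of $(\PP^1)^V$. For each ordered pair $(i,j)$ of adjacent vertices choose $a_{ij}\in\CC^*$, with $a_{ij}\neq a_{il}$ for $j\neq l$. To the edge $ij$ we attach the closure of a translated subtorus,
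\[C_{ij}=\{u_i=a_{ij},\ u_j=a_{ji}\}\subset(\PP^1)^V .\]
A family of these subvarieties has a common point exactly when its edges form a matching, and then the intersection is transversal. Hence the $C_{ij}$ form a building set whose nested sets are the matchings.

\begin{definition}
We denote by $Y_\Gamma$ the associated toric wonderful model \cite{DG,Li}. It is obtained by blowing up the $C_{ij}$ in any order. Its \emph{generators} are the pullbacks $x_i$ of the point classes of the factors $\PP^1$, and the classes $e_{ij}=e_{ji}$ of the exceptional divisors. The \emph{support} of $x_i$ is $\{i\}$, and that of $e_{ij}$ is $\{i,j\}$. A product of generators is \emph{admissible} if its factors have pairwise disjoint supports.
\end{definition}

The variety $Y_\Gamma$ is the fibre product of the individual blowups. For an induced subgraph $\Gamma'$ there is therefore a projection $Y_\Gamma\to Y_{\Gamma'}$, which pulls back each generator to the generator with the same name.

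\begin{proposition}\label{prop:ring}
The admissible monomials are a basis of $H^*(Y_\Gamma)$. The ideal of relations among the generators is generated by the set $\QQ$ of quadrics
\[x_i^2,\qquad x_ie_{ij},\qquad e_{ij}e_{il}\ \ (j\neq l),\qquad e_{ij}^2+x_ix_j .\]
\end{proposition}

\begin{proof}
The third relation holds because $C_{ij}\cap C_{il}=\emptyset$. The others are pulled back from $\PP^1$ or from the blowup of $\PP^1\times\PP^1$ at a point. These relations reduce every monomial to zero or, up to sign, to an admissible one. So it suffices to prove the first statement.

We use induction on the number of edges; the case without edges is clear. Let $\Gamma_1$ be obtained by deleting the edge $ij$, and $\Gamma_2$ by deleting the vertices $i$ and $j$. The transform of $C_{ij}$ in $Y_{\Gamma_1}$ is $Y_{\Gamma_2}$, and its generators are restrictions of those of $Y_{\Gamma_1}$. Theorem \ref{thm:blowup} gives
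\[H^*(Y_\Gamma)=H^*(Y_{\Gamma_1})\oplus e_{ij}H^*(Y_{\Gamma_2}).\]
The two summands account for the admissible monomials without and with the factor $e_{ij}$.
\end{proof}

\begin{remark}\label{rem:products}
For generators $v,w$, the product $vw$ is nonzero exactly when the supports are disjoint or $v=w=e_{ij}$ for some edge. For fixed $v$, the nonzero products $vw$ are, up to sign, distinct admissible monomials. Thus, over any field, if $v$ annihilates a linear combination of generators, it annihilates each generator occurring in it.
\end{remark}

\begin{definition}
Let $I\subset V$ and $J=V\setminus I$. The pair $(\Gamma,I)$ is \emph{suitable} if:
\begin{enumerate}[label=(G\arabic*)]
\item $\Gamma$ is connected and every vertex has degree at least $3$;
\item $\Gamma$ has no nontrivial automorphism;
\item $I=\{h_1,\dots,h_6\}$ consists of six pairwise non-adjacent vertices, and every vertex of $J$ has a neighbour in $J$.
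\end{enumerate}
\end{definition}

\begin{example}\label{ex:graph}
Let $N\geq10$. Arrange $J=\{1,\dots,N\}$ in a cycle, and join $h_s$ to $j\in J$ when $j\geq s$. Then $j$ has degree $2+\min(j,6)$, and $h_s$ has degree $N+1-s\geq5$. Conditions (G1) and (G3) are clear.

An automorphism fixes $1$ and $2$, the only vertices of degree $3$ and $4$. It fixes their only common neighbour $h_1$, so it preserves the set $J$ of neighbours of $h_1$. It fixes two adjacent vertices of the cycle, hence the whole cycle. Finally, the $h_s$ have distinct degrees. So (G2) holds, and suitable pairs exist for every $n=N+6\geq16$.
\end{example}

\section{Construction of the variety}\label{sec:construction}

Fix a suitable pair $(\Gamma,I)$ and an odd integer $d\geq3$. Let $N=|J|$, let $Y=Y_\Gamma$, and let $Y'$ be the model of the subgraph induced on $J$.

Let $\EE=\CC/\ZZ[\sqrt{-1}]$ and $A=\EE\times\EE$. Consider the homomorphisms $A\to\EE$ given by
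\[\lambda_1=z_1,\qquad\lambda_2=z_2,\qquad\lambda_3=z_1+z_2,\qquad\lambda_4=z_1+(1+\sqrt{-1})z_2 .\]
Both $(\lambda_1,\lambda_2)$ and $(\lambda_3,\lambda_4)$ are automorphisms of $A$. Let $\omega_k\in H^2(A)$ be the pullback of the point class by $\lambda_k$, and put $\Lambda_k=\lambda_k^*H^1(\EE)$. With coefficients in $\ZZ$ or in any field, $\Lambda_k$ is the radical of the form $(a,b)\mapsto\int_Aab\,\omega_k$ on $H^1(A)$.

Choose $c\in\EE$ with $2c\neq0$, and a morphism $\psi\colon\EE\to\PP^1$ of degree $d$. The map $z\mapsto(\wp(z),\wp(z-c))$ embeds $\EE$ in $\PP^1\times\PP^1$. Indeed, its components are the quotients by $z\mapsto-z$ and $z\mapsto 2c-z$, and these involutions agree at no point. Hence
\[\bigl(\wp(z_1),\ \wp(z_1-c),\ \wp(z_2),\ \wp(z_2-c),\ \psi\circ\lambda_3,\ \psi\circ\lambda_4\bigr)\]
embeds $A$ in $(\PP^1)^I$. The classes $x_{h_1},\dots,x_{h_6}$ restrict to
\[2\omega_1,\quad2\omega_1,\quad2\omega_2,\quad2\omega_2,\quad d\omega_3,\quad d\omega_4 .\]

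\begin{lemma}\label{lem:surface}
\begin{enumerate}
\item There is an integral quadratic form $\omega$ in the $x_h$, $h\in I$, with $\int_A\omega=1$.
\item Let $p$ be a prime and $a\in H^1(A;\FF_p)$. If $\int_Aab\,x_h=0$ for all $b\in H^1(A;\FF_p)$ and all $h\in I$, then $a=0$.
\item Let $T$ be an automorphism of $H^1(A)$ and let $\varepsilon=\pm1$. Suppose that
\[\int_ATa\cdot Tb\cdot x_h=\varepsilon\int_Aab\,x_h\qquad\text{for all $a,b\in H^1(A)$ and $h\in I$.}\]
Then $\varepsilon=1$, and $T$ is induced by multiplication by a unit of $\ZZ[\sqrt{-1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The integers $\int_Ax_{h_1}x_{h_3}=4$ and $\int_Ax_{h_5}x_{h_6}=d^2$ are coprime.

(2) The class $a$ lies in $\Lambda_1\cap\Lambda_2$ if $p$ is odd, and in $\Lambda_3\cap\Lambda_4$ if $p=2$. Both intersections are zero modulo $p$.

(3) The map $T$ preserves the four radicals $\Lambda_k$. In $H^1(A)=H^1(\EE)\oplus H^1(\EE)$ these are the two summands, the diagonal, and the graph of $(1+\sqrt{-1})^*$. The first three give $T=T_0\oplus T_0$, and the fourth shows that $T_0$ is $\ZZ[\sqrt{-1}]$-linear. As $H^1(\EE)$ is free of rank one over this ring, $T_0$ is multiplication by a unit, so $\det T_0=1$. Taking $a,b\in\Lambda_1$ and $h=h_3$ gives $\varepsilon=\det T_0$.
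\end{proof}

We now take the numbers $a_{ij}$ general. Precisely, for every $I'\subset I$ and every choice of neighbours $j(h)$, $h\in I'$, we require that $(a_{h,j(h)})_{h\in I'}$ be a regular value, possibly not attained, of $A\to(\PP^1)^{I'}$. Then
\[Z_0=A\times(\PP^1)^J\]
is transversal to every intersection of the $C_{ij}$. Its preimage $Z\subset Y$ is therefore the iterated blowup of $Z_0$ along the $Z_0\cap C_{ij}$. In particular $Z$ is smooth and connected, has codimension $4$, and maps birationally to $A\times Y'$.

\begin{definition}
Let $X=X(\Gamma,d)$ be the blowup of $Y$ along $Z$, and let $f$ be the class of the exceptional divisor.
\end{definition}

Thus $X$ is the wonderful model of the building set $\{C_{ij}\}\cup\{Z_0\}$. This building set is not well-connected: for instance, $Z_0\cap C_{h_5j}$ has $d$ components.

\begin{proposition}\label{prop:X}
The cohomology of $X$ is torsion free, and $\int_X\prod_{i\in V}x_i=1$. Moreover
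\[H^1(X)=0,\qquad H^2(X)=H^2(Y)\oplus\ZZ f,\qquad H^3(X)=fH^1(A).\]
For $y\in H^*(Y')$ and $\zeta\in H^*(A)$ we have
\begin{equation}\label{eq:integral}
\int_Xy\cdot f^4\zeta=-\int_{Y'}y\int_A\zeta .
\end{equation}
\end{proposition}

\begin{proof}
The induction of Proposition \ref{prop:ring} writes $H^*(Z)$ as a direct sum indexed by the matchings. Each summand is the shifted cohomology of the intersection of $Z_0$ with the corresponding centres. Such an intersection is a product of projective lines with $A$, with a smooth curve, or with a finite set. So $H^*(Z)$ is torsion free and $H^1(Z)=H^1(A)$. The claims now follow from Theorem \ref{thm:blowup} and \eqref{eq:fibre}, since $X\to(\PP^1)^V$ and $Z\to A\times Y'$ are birational.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $(\Gamma,I)$ be suitable and let $d\geq3$ be odd. Every closed topological manifold whose integral cohomology is isomorphic, as a graded ring, to that of $X(\Gamma,d)$ is asymmetric.

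In particular, for every $n\geq16$ there are infinitely many simply connected asymmetric manifolds of real dimension $2n$, pairwise not homotopy equivalent, which are smooth projective rational varieties.
\end{theorem}

The proof is given in Section \ref{sec:proof}.

\section{Automorphisms of the cohomology ring}\label{sec:aut}

All automorphisms in this section are graded ring automorphisms.

\begin{lemma}\label{lem:autY}
The classes of square zero span $H^2(Y;\CC)$. For every automorphism $g$ of $H^*(Y)$ there is a sign $\varepsilon$ such that $gx_i=\varepsilon x_i$ for all $i$. Moreover, $ge_{ij}=\pm e_{ij}$ for every edge.
\end{lemma}

\begin{proof}
Let $y=\sum\xi_ix_i+\sum\eta_{ij}e_{ij}$, where $\eta_{ij}=0$ if $ij$ is not an edge. In $y^2$, the coefficient of $x_ix_j$ is $2\xi_i\xi_j-\eta_{ij}^2$. The coefficient of $x_ke_{ij}$, for $k\neq i,j$, is $2\xi_k\eta_{ij}$.

Suppose $y^2=0$. If all the $\eta_{ij}$ vanish, then $y$ is a multiple of one $x_i$. If $\eta_{ij}\neq0$, then $\xi_k=0$ for $k\neq i,j$, and hence $\eta_{kl}=0$ for every other edge. The square zero locus is thus the union, over the edges, of the irreducible cones $\{2\xi_i\xi_j=\eta_{ij}^2\}$ in the spaces
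\[P_{ij}=\langle x_i,x_j,e_{ij}\rangle .\]
Each cone spans its $P_{ij}$. This proves the first claim, and shows that $g$ permutes the $P_{ij}$.

The nonzero intersections of two distinct $P_{ij}$ are exactly the lines $\CC x_i$. Therefore $g$ induces an automorphism of $\Gamma$, which is trivial by (G2). So $gx_i=\varepsilon_ix_i$ with $\varepsilon_i=\pm1$. The annihilator of $\{x_i,x_j\}$ in $P_{ij}$ is $\CC e_{ij}$, so $ge_{ij}=\pm e_{ij}$. The relation $e_{ij}^2=-x_ix_j$ gives $\varepsilon_i=\varepsilon_j$, and $\Gamma$ is connected.
\end{proof}

\begin{proposition}\label{prop:autX}
Every automorphism $g$ of $H^*(X)$ fixes all the $x_i$. If $g^p=1$ for a prime $p$, then $g$ acts trivially on $H^2(X;\FF_p)$ and on $H^3(X;\FF_p)$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:blowup},
\[H^4(X)=H^4(Y)\oplus fH^2(Z)\oplus\ZZ f^2 .\]
Hence every class of square zero in $H^2(X;\CC)$ lies in $H^2(Y;\CC)$. By Lemma \ref{lem:autY}, $g$ preserves $H^2(Y)$ and the subring $H^*(Y)$ that it generates. Let $\varepsilon$ be the sign given by that lemma. The annihilator of $H^{2n-2}(Y)$ in $H^2(X)$ is $\ZZ f$, so $gf=\pm f$. On $H^{2n}(X)$ the map $g$ is multiplication by $\varepsilon^n=\varepsilon^{N+6}$.

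Define an automorphism $T$ of $H^1(A)$ by $g(fa)=f\,Ta$, and put $\Pi=\prod_{j\in J}x_j$. For $h\in I$, formula \eqref{eq:integral} gives
\[\int_X(fa)(fb)\,f^2x_h\Pi=-\int_Aab\,x_h .\]
The map $g$ sends the integrand on the left to $\varepsilon^{N+1}(f\,Ta)(f\,Tb)f^2x_h\Pi$. It follows that
\[\int_ATa\cdot Tb\cdot x_h=\varepsilon\int_Aab\,x_h .\]
By Lemma \ref{lem:surface}(3), $\varepsilon=1$ and $T$ is a fourth root of unity.

Suppose $g^p=1$. If $p$ is odd, then $T=1$ and the signs on the $e_{ij}$ and on $f$ are positive. If $p=2$, then $T=\pm1$, and all signs disappear modulo $2$.
\end{proof}

\section{Recollection on equivariant cohomology}\label{sec:equivariant}

Until the end of Section \ref{sec:proof}, $M$ is a closed topological manifold with a fixed isomorphism $H^*(M)\cong H^*(X)$. As this ring is torsion free, $M$ is connected, orientable, and of dimension $2n$. We orient it by $\prod_ix_i$.

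Let a group $G$ of prime order $p$ act continuously on $M$, and put $\FF=\FF_p$. We use \v{C}ech cohomology, which agrees with singular cohomology on $M$. By Proposition \ref{prop:autX}, $G$ fixes the integral classes $x_i$, preserves the orientation, and acts trivially on $H^2(M;\FF)$ and $H^3(M;\FF)$. We make no assumption on its action in higher degrees, where the components of the intersections $Z_0\cap C_{ij}$ give further classes.

Write $H_G^*=H^*(EG\times_GM;\FF)$. The ring $H^*(G;\FF)$ has a basis $1,s,t,st,t^2,\dots$, with $\deg s=1$ and $\deg t=2$. The Bockstein satisfies $\beta s=t$ and $\beta t=0$. The multiplicative spectral sequence
\[E_2^{a,b}=H^a(G;H^b(M;\FF))\Longrightarrow H_G^{a+b}\]
defines a decreasing filtration $F^a$ on $H_G^*$. We denote the restriction of $\xi\in H^*_G$ to $M$ by $\bar\xi$, and call $\xi$ a \emph{lift} of $\bar\xi$.

No differential ends in the top row. This gives an $H^*(G;\FF)$-linear map
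\[\int^G\colon H_G^{2n+a}\to E_\infty^{a,2n}\subset H^a(G;\FF),\]
and it satisfies
\begin{equation}\label{eq:push}
\int^G\gamma\,\xi=\gamma\int_M\bar\xi\qquad\text{for }\gamma\in H^*(G;\FF),\ \xi\in H_G^{2n}.
\end{equation}

\begin{theorem}[{Localization, \cite[Chapter VII, \S1]{Bredon}}]\label{thm:loc}
Let $M^G$ be the fixed set. The restriction $H_G^*\to H^*(M^G;\FF)\otimes H^*(G;\FF)$ is an isomorphism in degrees greater than $2n$.
\end{theorem}

\begin{lemma}\label{lem:lifts}
\begin{enumerate}
\item Every class in $H^2(M;\FF)$ has a lift, unique up to a multiple of $t$.
\item Every lift of $x_i$ is killed by $\beta$.
\item $F^2H_G^4=tH_G^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniqueness in (1) follows from $H^1(M;\FF)=0$. Since $H^1(M)=0$ and $H^3(G;\ZZ)=0$, the invariant class $x_i$ survives in the integral spectral sequence. So it has a lift $\tilde x_i$ that is the reduction of an integral class. As $\beta t=0$, this proves (2).

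Formula \eqref{eq:push} with $\xi=\prod_i\tilde x_i$ shows that $H^*(G;\FF)\to H_G^*$ is injective. Thus $d_3\colon E_3^{0,2}\to E_3^{3,0}$ vanishes, which gives existence in (1). Finally, (3) follows from (1) and from the equalities $E_2^{2,2}=t\otimes H^2(M;\FF)$, $E_2^{3,1}=0$ and $E_2^{4,0}=\FF t^2$.
\end{proof}

\section{Lifting the relations}\label{sec:lifting}

Let $R=H^*(Y;\FF)$, and let $S\subset H_G^*$ be the subalgebra generated by $t$ and the lifts of the generators $x_i,e_{ij}$. We grade both rings by half the cohomological degree. The restriction $S\to R$ is surjective, and its kernel in degree one is $\FF t$.

\begin{lemma}\label{lem:cancel}
If $\xi\in S^k$ and $t^l\xi=0$ for some $l\geq0$, then $\bar\xi=0$.
\end{lemma}

\begin{proof}
For $\eta\in S^{n-k}$, formula \eqref{eq:push} gives $t^l\int_Y\bar\xi\bar\eta=0$. Poincar\'e duality on $Y$ concludes the proof.
\end{proof}

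\subsection{Removing the exceptional terms}
A lifted relation could a priori involve $H^3(M;\FF)$ and the class $f$. We show that the syzygies of $\QQ$ prevent this.

Call a generator \emph{inner} if its support lies in $J$. The inner generators are a basis of $H^2(Y';\FF)$. A \emph{syzygy} is an identity $\sum_\nu y_\nu q_\nu=0$ in the polynomial ring on the generators, where $q_\nu\in\QQ$ and each $y_\nu$ is a generator up to sign.

\begin{lemma}\label{lem:syzygy}
Let $W$ be an $\FF$-vector space and let $\varphi\colon\QQ\to W$ be a function. Suppose that
\[\sum_{y_\nu\ \mathrm{inner}}y_\nu\otimes\varphi(q_\nu)=0\quad\text{in }H^2(Y';\FF)\otimes W\]
for every syzygy in which $\varphi(q_\nu)=0$ whenever $y_\nu$ is not inner. Then $\varphi=0$.
\end{lemma}

\begin{proof}
Let $j\in J$. By (G3) there is an inner generator $e'=e_{jl}$. Let $v=x_j$, or $v=e_{jh}$ with $h\neq l$. The syzygy $e'\cdot(x_jv)=x_j\cdot(e'v)$ gives $\varphi(x_jv)=\varphi(e'v)=0$. Hence $\varphi$ vanishes on $x_j^2$ and on all the $x_je_{jh}$.

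By (G3), every edge generator has the form $e=e_{jh}$ with $j\in J$. Let $ev$ be a monomial in $\QQ$, and put $q=e^2+x_jx_h$. The syzygies
\begin{align*}
x_j\cdot(ev)&=v\cdot(x_je),\\
x_j\cdot q&=e\cdot(x_je)+x_h\cdot(x_j^2),\\
x_j\cdot(x_h^2)&=x_h\cdot q-e\cdot(x_he)
\end{align*}
show in turn that $\varphi$ vanishes on $ev$, on $q$, and on $x_h^2$. These cases exhaust $\QQ$.
\end{proof}

\begin{proposition}\label{prop:flat}
If $\xi\in S^2$ and $\bar\xi=0$, then $\xi\in tS^1$.
\end{proposition}

\begin{proof}
Fix lifts of the generators and of $f$. For a polynomial $q$ in these classes, let $\tilde q$ be its value on the lifts. By Proposition \ref{prop:ring}, it suffices to prove that $\tilde q\in tS^1$ for $q\in\QQ$. Note that every syzygy gives $\sum_\nu\tilde y_\nu\tilde q_\nu=0$. Below, $m$ is an arbitrary element of $H^{2N-2}(Y';\FF)$, written as a polynomial in the inner generators.

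\emph{Terms of degree three.} Since $q$ vanishes on $M$, we have $\tilde q\in F^1H_G^4$. No differential ends in the column $a=1$, so $E_\infty^{1,b}\subset E_2^{1,b}$. The class of $\tilde q$ in $E_2^{1,3}=s\otimes H^3(M;\FF)$ has the form $s\otimes f\alpha(q)$, with $\alpha(q)\in H^1(A;\FF)$. Each syzygy gives
\[\sum_\nu y_\nu\cdot\bigl(s\otimes f\alpha(q_\nu)\bigr)=0\quad\text{in }H^1(G;H^5(M;\FF)).\]
For $b\in H^1(A;\FF)$ and $h\in I$, the class $m\,x_hf^2\cdot(fb)\in H^{2n-5}(M;\FF)$ is $G$-invariant, being a polynomial in classes of degrees two and three. We multiply by it and apply \eqref{eq:integral}. If $\alpha(q_\nu)=0$ whenever $y_\nu$ is not inner, the result is
\[\sum_{y_\nu\ \mathrm{inner}}\int_{Y'}y_\nu m\int_A\alpha(q_\nu)\,b\,x_h=0 .\]
By Lemma \ref{lem:surface}(2) and Poincar\'e duality on $Y'$, the function $\alpha$ satisfies the hypothesis of Lemma \ref{lem:syzygy}. Hence $\alpha=0$ and $\tilde q\in F^2H_G^4$.

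\emph{Terms involving $f$.} By Lemma \ref{lem:lifts} we can now write
\[\tilde q=t\bigl(L_q+\delta(q)\tilde f\bigr),\qquad L_q\in S^1,\quad\delta(q)\in\FF .\]
Let $\mu=m\,\omega f^3$, with $\omega$ as in Lemma \ref{lem:surface}(1). Multiply a lifted syzygy by $\tilde\mu$ and use \eqref{eq:push}. This gives
\[\sum_\nu\int_X\mu\,y_\nu\bigl(\bar L_{q_\nu}+\delta(q_\nu)f\bigr)=0 .\]
The terms containing $\bar L_{q_\nu}$ vanish by \eqref{eq:fibre}, because $Z$ has codimension $4$. If $\delta(q_\nu)=0$ whenever $y_\nu$ is not inner, then \eqref{eq:integral} yields
\[\sum_{y_\nu\ \mathrm{inner}}\delta(q_\nu)\int_{Y'}y_\nu m=0 .\]
So Lemma \ref{lem:syzygy} applies to $\delta$ as well. Therefore $\delta=0$ and $\tilde q=tL_q$.
\end{proof}

\subsection{Lifts of square zero}
The rest of the argument takes place in $S$. We use Proposition \ref{prop:flat} to write lifted relations in the form $tL$, with $L\in S^1$. We use Lemma \ref{lem:cancel} to cancel $t$ and pass to $R$, and Remark \ref{rem:products} to compare coefficients there.

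\begin{lemma}\label{lem:edge}
One can choose a lift $\tilde e_{ij}$ of each $e_{ij}$ so that:
\begin{enumerate}
\item $\tilde e_{ij}$ is annihilated by some lift of $x_i$ and by some lift of $x_j$;
\item $\tilde e_{ij}\tilde e_{il}=0$ for $j\neq l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $e=e_{ij}$, take arbitrary lifts, and write $\tilde e\tilde x_i=tL$. We claim that $\bar L\in\langle e,x_i\rangle$.

Let $v$ be a generator with $ev=0$, and write $\tilde e\tilde v=tL'$. Then $t(\tilde vL-\tilde x_iL')=0$, so $v\bar L\in x_iR^1$. For $v=x_j$, this shows that only $x_i$, $x_j$ and the $e_{jk}$ can occur in $\bar L$. For $v=e_{jk}$ with $k\neq i$, it excludes $e_{jk}$, because $e_{jk}^2=-x_jx_k$ does not occur in $x_iR^1$.

Now choose a neighbour $l\neq j$ of $i$. Since $x_ie_{il}=0$, the same argument gives $e_{il}\bar L\in eR^1$. The monomial $e_{il}x_j$ does not occur in $eR^1$, so $x_j$ does not occur in $\bar L$. This proves the claim.

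By the claim, after changing $\tilde e$ and $\tilde x_i$ by multiples of $t$, we have $\tilde e\tilde x_i=c_1t^2$ for some $c_1\in\FF$. Apply the claim to $x_j$, this time changing only $\tilde x_j$. We obtain $\tilde e\tilde x_j=c_2t\tilde x_j+c_3t^2$. Computing $\tilde e\tilde x_i\tilde x_j$ in two ways gives
\[c_1t^2\tilde x_j=c_2t\,\tilde x_i\tilde x_j+c_3t^2\tilde x_i .\]
Hence $c_2x_ix_j=0$, so $c_2=0$. Then $c_1x_j=c_3x_i$, so $c_1=c_3=0$.

(2) Write $\tilde e_{ij}\tilde e_{il}=tL$. By (1), this class is annihilated by suitable lifts of $x_i$, $x_j$ and $x_l$. So these three generators annihilate $\bar L$. No support contains three vertices, hence $\bar L=0$ and $L=c_1t$ for some $c_1\in\FF$. Multiplying again by the suitable lift of $x_j$ gives $c_1x_j=0$, so $c_1=0$.
\end{proof}

\begin{proposition}\label{prop:square}
Every $x_i$ has a lift $\tilde x_i$ with $\tilde x_i^2=0$.
\end{proposition}

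\begin{proof}
Let $\tilde x$ be any lift of $x_i$. For a neighbour $j$ of $i$, write $\tilde e_j$ for the lift $\tilde e_{ij}$ of Lemma \ref{lem:edge}. There are a scalar $w_j\in\FF$ and a lift $\tilde z_j$ of $x_j$ such that
\[(\tilde x-w_jt)\,\tilde e_j=0,\qquad\tilde z_j\tilde e_j=0 .\]
The relation $e_{ij}^2+x_ix_j=0$ lifts to
\begin{equation}\label{eq:chern}
\tilde e_j^2+(\tilde x-w_jt)\,\tilde z_j=tL_j .
\end{equation}
Let $\gamma_j$ be the coefficient of $x_j$ in $\bar L_j$.

Multiply \eqref{eq:chern} by $\tilde e_l$, where $l\neq j$ is another neighbour of $i$. We get $(w_l-w_j)\,t\tilde e_l\tilde z_j=t\tilde e_lL_j$. Since $e_{il}x_j\neq0$, it follows that
\[\gamma_j=w_l-w_j .\]
The vertex $i$ has at least three neighbours. Given two of them, $l$ and $l'$, we may take for $j$ a third, and then $w_l=w_{l'}$. So all the $w_j$ are equal and all the $\gamma_j$ vanish. After changing $\tilde x$ we may assume that $w_j=0$, that is, $\tilde x\tilde e_j=0$ for all $j$.

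Write $\tilde x^2=tL$. Then $e_{ij}\bar L=0$ for every neighbour $j$. The only generator annihilated by all these $e_{ij}$ is $x_i$. Indeed, $e_{ij}^2\neq0$, and a support that avoids $i$ cannot contain three neighbours. Thus $L=c_1\tilde x+c_2t$ with $c_1,c_2\in\FF$. From $0=\tilde e_j\tilde x^2=c_2t^2\tilde e_j$ we get $c_2=0$, so $\tilde x^2=c_1t\tilde x$.

Finally, multiply \eqref{eq:chern} by $\tilde x$. This gives $c_1t\,\tilde x\tilde z_j=t\tilde xL_j$. Comparing the coefficients of $x_ix_j$, we find $c_1=\gamma_j=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $M$ is not asymmetric. Then a group $G$ of prime order $p$ acts nontrivially on it, and $M^G$ is a proper closed subset of the connected manifold $M$. By Alexander duality, $H^{2n}(M^G;\FF)=0$.

Take the lifts $\tilde x_i$ of Proposition \ref{prop:square}. The restriction of $\tilde x_i$ to $M^G\times BG$ has the form
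\[x_i|_{M^G}+b_is+w_it,\qquad b_i\in H^1(M^G;\FF),\quad w_i\in H^0(M^G;\FF).\]
Its Bockstein vanishes by Lemma \ref{lem:lifts}(2). The component of this Bockstein in $H^1(M^G;\FF)\otimes t$ is $\pm b_it$, so $b_i=0$. The equation $\tilde x_i^2=0$ gives $w_i^2=0$. As $w_i$ is a locally constant function with values in a field, $w_i=0$.

Hence $\prod_i\tilde x_i$ restricts to $\prod_ix_i|_{M^G}\in H^{2n}(M^G;\FF)=0$. By Theorem \ref{thm:loc}, $t\prod_i\tilde x_i=0$ in $H_G^{2n+2}$. On the other hand, \eqref{eq:push} gives
\[\int^Gt\prod_{i\in V}\tilde x_i=t\neq0 .\]
This contradiction proves the first statement.

The variety $X(\Gamma,d)$ is an iterated blowup of $(\PP^1)^n$ along smooth centres. It is therefore smooth, projective, rational and simply connected. Example \ref{ex:graph} provides a suitable pair for each $n\geq16$. Since $Z_0\cap C_{h_5j}$ has $d$ components, we have $b_4(X)\geq b_2(Z)\geq d$. Letting $d$ grow gives infinitely many homotopy types.
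\end{proof}

\section{A remark on real structures}\label{sec:real}

Complex conjugation is a nontrivial involution on the complex points of any smooth real variety of positive dimension. By Theorem \ref{thm:main}, the rational variety $X$ therefore does not have the integral cohomology ring of any smooth projective variety defined over $\mathbb{R}$.

The last blowup is what makes this possible. If the $a_{ij}$ are real, then $Y$ carries a conjugation, and its symmetry can be no larger.

\begin{proposition}
If $\Gamma$ satisfies \textup{(G1)} and \textup{(G2)}, then a finite group acting effectively on $Y_\Gamma$ has order at most two.
\end{proposition}

\begin{proof}
The sign $\varepsilon$ of Lemma \ref{lem:autY} is a character of the group. An element of prime order $p$ in its kernel fixes the $x_i$ and acts trivially on $H^2(Y_\Gamma;\FF_p)$. For $M=Y_\Gamma$, Proposition \ref{prop:flat} follows directly from Lemma \ref{lem:lifts}(3), because $H^3=0$ and there is no class $f$. The remaining arguments of Sections \ref{sec:equivariant}--\ref{sec:proof} apply unchanged, and show that the element acts trivially. So the kernel is trivial.
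\end{proof}

We have not tried to optimize the bound $n\geq16$. The construction does not determine the least dimension of a simply connected asymmetric manifold, and it gives no example of odd real dimension.

\end{document}
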